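\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Hypersurfaces under a lower Ricci bound]{Sobolev inequalities on hypersurfaces and minimal graphs under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every hypersurface of a manifold with Ricci curvature bounded below satisfies the $L^2$ form of the Michael--Simon inequality. Neither a sectional curvature bound nor noncollapsing is assumed. In four-manifolds of nonnegative Ricci curvature we find the sharp constant. We deduce the Bombieri--De Giorgi--Miranda gradient estimate for minimal graphs in products and in conformal cones, with a constant that depends on the base only through its dimension and a lower Ricci bound. Under the same hypothesis we prove Poincar\'e and Harnack inequalities of Bombieri--Giusti type on area minimizing boundaries, in all dimensions. In particular, over any complete manifold of nonnegative Ricci curvature, minimal graphs of linear growth have bounded gradient, and area minimizing boundaries in a half-space are slices.
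\end{abstract}
\maketitle

\section{Introduction}
How much curvature control does the a priori theory of minimal hypersurfaces need? Our starting point is the work of Gao and Zhou \cite{GZ} on conformal cones, that is, on cylinders $\Omega^n\times I$ with a metric $\phi^2(r)(g_\Omega+dr^2)$. They solve the area minimizing problem there by graphs of solutions to
\begin{equation}\label{eq:graph}
\dv\Big(\frac{Du}{W}\Big)=\frac{\beta(u)}{W},\qquad W=\sqrt{1+|Du|^2},
\end{equation}
where $\beta=n\phi'/\phi$. For $\beta=0$ this is the minimal surface equation.

Their theory has two geometric inputs. One is the absence of closed minimal hypersurfaces in $\bar\Omega$, a condition which White \cite{Wh} related, by a compactness argument, to isoperimetric inequalities for hypersurfaces. The other is an interior gradient estimate, stated in \cite[section 2.2]{GZ} with a constant that involves no curvature except the Ricci curvature. This is the natural dependence, since no other curvature occurs in the Jacobi operator. The classical proofs, however, need more.

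Three Euclidean theorems are at stake. The first is the Sobolev inequality of Michael and Simon \cite{MS}. The second is the gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM}. The third is the Poincar\'e inequality of Bombieri and Giusti \cite{BG} on area minimizing boundaries, with the Harnack inequality that follows from it.

The first theorem was extended by Hoffman--Spruck \cite{HS} under bounds on the sectional curvature and the injectivity radius, by Brendle \cite{Br} to nonnegative sectional curvature, and by Ma--Wu \cite{MW} to nonnegative intermediate Ricci curvature. Gradient estimates under a lower Ricci bound together with further curvature assumptions are due to Rosenberg--Schulze--Spruck \cite{RSS}, Ding--Jost--Xin \cite{DJX} and Colombo--Gama--Mari--Rigoli \cite{CGMR}. The work closest to ours is that of Ding \cite{D2}. He used Cheeger--Colding theory to prove Sobolev, Poincar\'e and gradient estimates on minimal graphs, with constants depending on a lower Ricci bound and a lower volume bound. With $\Ric\geq0$ alone, entire solutions of the minimal surface equation are known to be constant if they are positive \cite{CMMR,D1} or if their negative part grows sublinearly \cite{D3}.

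The obstacle is the formula $\Delta_\Sigma v=\Delta v-D^2v(\nu,\nu)-H\partial_\nu v$ on a hypersurface $\Sigma$ with unit normal $\nu$ and mean curvature $H=\dv\nu$. The classical proofs apply it to a distance function, and the Ricci curvature gives no pointwise control of $D^2v(\nu,\nu)$. We show that a lower Ricci bound is nevertheless enough.

\begin{theorem}\label{thm:sob}
Let $N$ be a complete manifold of dimension $n+1\geq3$ with $\Ric\geq-\Lambda R^{-2}$ on $B_{20R}(o)$, where $\Lambda\geq0$. Let $\Sigma$ be any $C^2$ hypersurface immersed in $B_R(o)$, and let $\vp$ be a Lipschitz function with compact support on $\Sigma$. Put
\[
V=\frac{\vol B_R(o)}{R},\qquad Q(\vp)=\int_\Sigma R^2|\nabla\vp|^2+(1+R^2H^2)\vp^2 .
\]
Then, with $C=C(n,\Lambda)$,
\begin{align}
\int_\Sigma|\vp|^{2+\frac4n}&\leq CV^{-\frac2n}\,Q(\vp)\Big(\int_\Sigma\vp^2\Big)^{\frac2n},\label{eq:moser}\\
\Big(\int_\Sigma|\vp|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}&\leq CV^{-\frac2n}\,Q(\vp)\qquad\text{if }n\geq3.\label{eq:sob}
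\end{align}
\end{theorem}

If $\Ric\geq0$, $n\geq3$ and $N$ has asymptotic volume ratio $\Theta>0$, we may let $R\to\infty$ and obtain
\[
\Theta^{2/n}\|\vp\|^2_{L^{2n/(n-2)}(\Sigma)}\leq C(n)\int_\Sigma|\nabla\vp|^2+H^2\vp^2 .
\]
For embedded hypersurfaces of dimension three we find the sharp form of this inequality (Theorem \ref{thm:sharp}).

From Theorem \ref{thm:sob} we deduce that solutions of \eqref{eq:graph} satisfy
\[
|Du(o)|\leq\exp\Big(C+C\,\frac{\sup_{B_R(o)}u-u(o)}{R}\Big)
\]
under a lower Ricci bound alone (Theorem \ref{thm:grad}). Under the same hypothesis we prove the $L^2$ Neumann--Poincar\'e inequality on every area minimizing boundary, singular or not (Theorem \ref{thm:poinc}). For $\Ric\geq0$ it gives a Harnack inequality, a half-space theorem and a polynomial gradient bound for entire minimal graphs (Corollary \ref{cor:appl}). The proofs use no limit spaces. We do not obtain the $L^1$ forms of the Sobolev and Poincar\'e inequalities.

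Our method is to regard a function on $\Sigma$ as a charge and to study its potential $h$ in $N$. We integrate Bochner's formula for $h^{-q}|Dh|^2$ over $N\setminus\Sigma$. The boundary terms are those of Reilly \cite{Re}, and the trace-free second fundamental form cancels between the two sides of $\Sigma$. That this form enters with opposite signs on the two sides is the observation behind the eigenvalue estimate of Choi and Wang \cite{CW}. The exponents $q=1$, $2$ and $0$ lead to Theorems \ref{thm:sob}, \ref{thm:sharp} and \ref{thm:poinc} respectively.

Section 2 contains the integral formula and section 3 the Sobolev inequalities. Section 4 treats equation \eqref{eq:graph}, and section 5 area minimizing boundaries. Section 6 shows that two of our hypotheses cannot be dropped. Standard iteration arguments are collected in appendix A.

\section{A Reilly formula on both sides of a hypersurface}
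This section fixes notation and derives the formula on which all later estimates rest.

\subsection{Preliminaries}
Throughout, $N$ is smooth, complete, connected and of dimension $n+1\geq3$. We write $D,\Delta,\vol$ for the gradient, Laplacian and volume of $N$, and $\nabla,\Delta_\Sigma,|\cdot|$ for the gradient, Laplacian and area of $\Sigma$. The mean of $v$ over a ball $B$ is $v_B$, and $2^*=2(n+1)/(n-1)$.

Suppose $\Ric\geq-\Lambda r^{-2}$ on $B_{10r}(x)$, and put $B=B_r(x)$. We use the Bishop--Gromov and Laplacian comparison theorems and the following facts, in which $C=C(n,\Lambda)$; see \cite{Bu,SC}. For Lipschitz $v$,
\begin{equation}\label{eq:buser}
\int_B|v-v_B|\leq Cr\int_B|Dv|.
\end{equation}
If $v$ is a $BV$ function supported in $\bar B$, then
\begin{equation}\label{eq:amb}
\|v\|_{L^{(n+1)/n}}\leq C(\vol B)^{-\frac1{n+1}}\int (r|Dv|+|v|),
\end{equation}
and the term $|v|$ may be omitted if $B_{10r}(x)\neq N$. Applied to a power of $|v|$, \eqref{eq:amb} gives the corresponding embedding of $W^{1,2}$ in $L^{2^*}$. Finally, a nonnegative harmonic function $v$ on $B$ satisfies the Cheng--Yau estimate $|Dv(x)|\leq Cv(x)/r$ \cite{CY}.

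\subsection{Single layer potentials}
Let $\Sigma$ be a smooth hypersurface in an open set $\mathcal O\subset N$, let $\sigma\in C_c^\infty(\Sigma)$, and let $\mu\geq0$ be a constant. We consider weak solutions $h\in W^{1,2}_{loc}(\mathcal O)$ of
\begin{equation}\label{eq:pot}
-\Delta h+\mu h=\sigma\delta_\Sigma,
\end{equation}
where $\sigma\delta_\Sigma$ is the measure $v\mapsto\int_\Sigma\sigma v$. We assume that either
\begin{itemize}
\item[(a)] $\Sigma$ is embedded, or
\item[(b)] $\Sigma$ is immersed with normal crossings and $\sigma\geq0$.
\end{itemize}
Near any point, $\spt\sigma$ lies in finitely many embedded sheets. If $z_i$ are the signed distances to these sheets, then
\begin{equation}\label{eq:local}
h=a_0+\sum_i|z_i|a_i,\qquad a_0,a_i\text{ smooth},\quad a_i=-\sigma/2\ \text{ on }\{z_i=0\}.
\end{equation}
To see this, choose the Taylor series of $a_i$ along the sheet so that $(-\Delta+\mu)(z_ia_i)$ vanishes there to infinite order. Then $a_0$ is smooth by elliptic regularity. Thus $h$ is locally Lipschitz and is smooth up to $\Sigma$ from each side.

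In case (a) we shall also meet densities $\sigma=c_1+c_2h$ with $c_1,c_2\in C_c^\infty(\Sigma)$. These are automatically smooth, because $h|_\Sigma$ has one more derivative than $\sigma$ in the Sobolev scale.

Away from the crossings choose a local unit normal $\nu$. Let $b_+$ be the value of $\partial_\nu h$ from the side into which $\nu$ points, and $b_-$ the value from the other side. Then $\sigma=b_--b_+$, and we put $\tau=b_-+b_+$. Neither $H\tau$ nor $\tau^2$ depends on the choice of $\nu$.

\begin{lem}\label{lem:reilly}
Let $q\geq0$, assume $h>0$ if $q>0$, and put $G_q=h^{-q}|Dh|^2$. For every Lipschitz $\eta\geq0$ with compact support in $\mathcal O$,
\[
\int_{\mathcal O\setminus\Sigma}\dv(\eta DG_q)\leq\int_\Sigma h^{-q}\big(\eta I_q+2\sigma\la\nabla\eta,\nabla h\ra\big),
\]
where
\[
I_q=4\la\nabla\sigma,\nabla h\ra+2\mu h\sigma-2H\sigma\tau-\frac{q\sigma}{h}\Big(3|\nabla h|^2+\frac{\sigma^2+3\tau^2}4\Big).
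\]
\end{lem}

\begin{proof}
Write $[F]=F_--F_+$ for the jump of $F$ across $\Sigma$. By \eqref{eq:local} and the divergence theorem, the left side equals $\int_\Sigma\eta[\partial_\nu G_q]$. Let $A(X,Y)=\la D_X\nu,Y\ra$. On either side, with $b=b_\pm$ and $X$ tangent to $\Sigma$,
\[
D^2h(\nu,X)=X(b)-A(X,\nabla h),\qquad D^2h(\nu,\nu)=\mu h-\Delta_\Sigma h-Hb.
\]
Therefore
\begin{equation}\label{eq:normal}
\tfrac12\partial_\nu|Dh|^2=\la\nabla b,\nabla h\ra-A(\nabla h,\nabla h)+b(\mu h-\Delta_\Sigma h)-Hb^2 .
\end{equation}
The term $A(\nabla h,\nabla h)$ has no jump. Moreover $[b]=\sigma$, $[b^2]=\sigma\tau$ and $[b^3]=\sigma(\sigma^2+3\tau^2)/4$. Hence
\begin{align*}
h^q[\partial_\nu G_q]={}&2\la\nabla\sigma,\nabla h\ra+2\sigma(\mu h-\Delta_\Sigma h)-2H\sigma\tau\\
&-\frac{q\sigma}h\Big(|\nabla h|^2+\frac{\sigma^2+3\tau^2}4\Big).
\end{align*}
The lemma now follows from
\[
-\int_\Sigma\eta h^{-q}\sigma\,\Delta_\Sigma h\leq\int_\Sigma\la\nabla(\eta h^{-q}\sigma),\nabla h\ra .
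\]
In case (a) this is an equality. In case (b), \eqref{eq:local} shows that the distributional Laplacian of $h|_\Sigma$ is the pointwise Laplacian plus a nonpositive measure on the crossings. Since $\eta h^{-q}\sigma\geq0$, the inequality holds.
\end{proof}

\section{The Sobolev inequality}
We first prove Theorem \ref{thm:sob} and then determine the best constant when $n=3$.

\subsection{The proof of Theorem \ref{thm:sob}}
By Lemma \ref{lem:trunc} it suffices to prove the following Faber--Krahn inequality.

\begin{pro}\label{pro:fk}
In the setting of Theorem \ref{thm:sob},
\begin{equation}\label{eq:fk}
\int_\Sigma\vp^2\leq C(n,\Lambda)\Big(\frac{|\{\vp\neq0\}|}{V}\Big)^{2/n}Q(\vp).
\end{equation}
\end{pro}

\begin{proof}
Scale so that $R=1$, and write $B_r=B_r(o)$. Smooth immersions with normal crossings are $C^2$ dense among immersions \cite[Chapter III, \S3]{GG}, so we may assume that $\Sigma$ is one. Mollifying $(|\vp|-\eps)_+$, we may assume that $\vp$ is smooth. Normalize $\int_\Sigma\vp^2=1$, so that $Q=Q(\vp)\geq1$. Put
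\[
\sigma=\vp^2,\qquad\mu=C_0Q,
\]
where $C_0\geq1+2\Lambda$ is chosen in Step 2. Until then the constants $C$ depend only on $n$ and $\Lambda$, and not on $C_0$.

Let $h\in W^{1,2}_0(B_3)$ solve \eqref{eq:pot}. Then $h>0$ in $B_3$. Testing with $\min(h/s,1)$ and letting $s\to0$ gives
\begin{equation}\label{eq:mass}
\mu\int_{B_3}h\leq1.
\end{equation}
Let $0\leq\zeta\leq1$ equal $1$ on $B_1$ and $0$ outside $B_2$, with $|D\zeta|\leq1$. Put $G=G_1=|Dh|^2/h$.

\emph{Step 1.} We show that
\begin{equation}\label{eq:key}
\int_N\zeta^4G\leq C,\qquad\int_\Sigma\frac{\sigma^3}{h^2}\leq C\mu .
\end{equation}
Off $\Sigma$ the function $u=\log h$ satisfies $\Delta u=\mu-|Du|^2$, and $G=h|Du|^2$. Since $\mu\geq2\Lambda$, Bochner's formula gives
\[
\Delta G=2h|D^2u|^2+2h\Ric(Du,Du)+\mu G\geq2h|D^2u|^2 .
\]
Put $P=|D^2u|+\mu$. The equation for $u$ gives $|Du|^2\leq CP$. Hence
\[
\Delta G\geq hP^2-2\mu^2h,\qquad|DG|\leq ChP^{3/2},\qquad\mu G\leq ChP^2 .
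\]
By Young's inequality, $4\zeta^3|DG|\leq\frac12\zeta^4hP^2+Ch$. Thus
\[
\dv(\zeta^4DG)\geq C^{-1}\mu\zeta^4G-C\mu^2h\qquad\text{off }\Sigma.
\]
On $\Sigma$ we complete two squares:
\begin{align*}
\frac{I_1}h&=8\vp\la\nabla\vp,\nabla u\ra-3\vp^2|\nabla u|^2-\vp^2\Big(\frac{2H\tau}h+\frac{3\tau^2}{4h^2}\Big)+2\mu\vp^2-\frac{\sigma^3}{4h^2}\\
&\leq\frac{16}3|\nabla\vp|^2+\frac43H^2\vp^2+2\mu\vp^2-\frac{\sigma^3}{4h^2}.
\end{align*}
Now Lemma \ref{lem:reilly} with $\eta=\zeta^4$, together with \eqref{eq:mass} and $Q\leq\mu$, gives \eqref{eq:key}.

\emph{Step 2.} We bound $h$ on a set which carries half of the mass of $\sigma$. By \eqref{eq:mass} and \eqref{eq:key}, the function $\zeta^2\sqrt h$ has $W^{1,2}$ norm at most $C$. For $K>0$ we have $\vol\{h>K\}\leq(\mu K)^{-1}$. So the inequalities of H\"older and Sobolev in $N$ give
\[
\int_{\{h>K\}}\zeta^4h\leq C(V\mu K)^{-\frac2{n+1}}.
\]
For $L>0$ test \eqref{eq:pot} with $\zeta^4\min(L^{-1}\log_+(h/K),1)$. Using $|Dh|=\sqrt{Gh}$, we obtain
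\begin{align*}
\int_{\Sigma\cap\{h\geq e^LK\}}\sigma&\leq\frac1L\int_N\zeta^4G+4\int_N\zeta^3|Dh|+\mu\int_{\{h>K\}}\zeta^4h\\
&\leq\frac CL+\frac C{\sqrt\mu}+C\mu(V\mu K)^{-\frac2{n+1}}.
\end{align*}
Take $K=C_0'\mu^{(n-1)/2}/V$. Fix $L$, $C_0$ and $C_0'$, depending only on $n$ and $\Lambda$, so that the right side is at most $\frac12$.

\emph{Step 3.} By Step 2 and H\"older's inequality,
\[
\frac12\leq\int_{\Sigma\cap\{h<e^LK\}}\sigma\leq\Big(\int_\Sigma\frac{\sigma^3}{h^2}\Big)^{1/3}\Big(e^LK\,|\{\vp\neq0\}|\Big)^{2/3}.
\]
With \eqref{eq:key} this gives $|\{\vp\neq0\}|\geq C^{-1}V\mu^{-n/2}$, which is \eqref{eq:fk}.
\end{proof}

\subsection{The sharp constant in dimension three}

\begin{theorem}\label{thm:sharp}
Let $N^4$ be complete with $\Ric\geq0$ and
\[
\Theta=\lim_{r\to\infty}\frac{\vol B_r(o)}{\pi^2r^4/2}>0.
\]
For every smooth embedded hypersurface $\Sigma$ and every $\vp\in C_c^\infty(\Sigma)$,
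\begin{equation}\label{eq:sharp}
\int_\Sigma|\nabla\vp|^2+\frac1{12}H^2\vp^2\geq\frac34(2\pi^2\Theta)^{2/3}\Big(\int_\Sigma\vp^6\Big)^{1/3}.
\end{equation}
\end{theorem}

\begin{Rem}
The number $\frac34(2\pi^2)^{2/3}$ is the best Sobolev constant of $\R^3$. If $N$ is a cone outside a compact set, equality holds for $\vp=1$ on large cross-sections. The subharmonic function used below is familiar from the monotonicity formulas of Colding \cite{Co} and Agostiniani--Fogagnolo--Mazzieri \cite{AFM}.
\end{Rem}

\begin{proof}
We use Brendle's isoperimetric inequality \cite{Br}: every bounded smooth domain $\Omega\subset N$ satisfies
\begin{equation}\label{eq:iso}
|\partial\Omega|^4\geq128\pi^2\Theta\,(\vol\Omega)^3 .
\end{equation}
In particular the completion of $C_c^\infty(N)$ in the norm $\|Dh\|_{L^2}$ embeds in $L^4$. Assume $\vp\not\equiv0$, and minimize $\int_N|Dh|^2$ in this space subject to $\int_\Sigma\vp^2h^2=1$. The trace on $\spt\vp$ is compact, so there is a minimizer $h\geq0$. It is superharmonic and hence positive. After multiplying $\vp$ by a constant, $h$ solves \eqref{eq:pot} with $\mu=0$ and $\sigma=\vp^2h$. Since $h\in L^4$, the mean value inequality gives $h\to0$ at infinity. The Cheng--Yau estimate gives $G_2\to0$ at infinity.

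Put $u=\log h$, so that $G_2=|Du|^2$. Off $\Sigma$ the tensor $T=D^2u-du\otimes du$ has trace $-2|Du|^2$. As $N$ has dimension four, $|T|^2\geq|Du|^4$, and Bochner's formula gives
\[
\tfrac12\Delta G_2=|T|^2-|Du|^4+\Ric(Du,Du)\geq0.
\]
On $\Sigma$,
\begin{align*}
\frac{I_2}{h^2}&=8\vp\la\nabla\vp,\nabla u\ra-2\vp^2|\nabla u|^2-\vp^2\Big(\frac{2H\tau}h+\frac{3\tau^2}{2h^2}\Big)-\frac{\vp^6}2\\
&\leq8|\nabla\vp|^2+\frac23H^2\vp^2-\frac{\vp^6}2.
\end{align*}
Let $\mathcal B$ be the integral over $\Sigma$ of the last expression.

Let $0<s<t<\min_{\spt\vp}h$ be regular values of $h$, and put $\Phi(t)=\int_{\{h=t\}}G_2|Dh|$. Lemma \ref{lem:reilly} with $\eta=\min((h-s)_+/(t-s),1)$ gives
\[
\mathcal B\geq\frac1{t-s}\int_{\{s<h<t\}}\la Dh,DG_2\ra=\frac{\Phi(t)-\Phi(s)}{t-s}.
\]
Since $\int_{\{h=s\}}|Dh|=\int_\Sigma\sigma$, we have $\Phi(s)\to0$ as $s\to0$. Hence $\mathcal B>0$ and $\int_{\{h=t\}}|Dh|^3\leq\mathcal Bt^3$.

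Put $v(t)=\vol\{h>t\}$. By \eqref{eq:iso}, H\"older's inequality and the coarea formula,
\[
128\pi^2\Theta\,v(t)^3\leq|\{h=t\}|^4\leq\mathcal B\,t^3(-v'(t))^3
\]
for almost every small $t$. Thus $v(t)\geq ct^{-a}$ for small $t$, where $c>0$ and $a^3=128\pi^2\Theta/\mathcal B$. On the other hand $\int_N|D\min(h,t)|^2=t\int_\Sigma\sigma$, so the embedding in $L^4$ gives $v(t)=O(t^{-2})$. Therefore $a\leq2$, that is, $\mathcal B\geq16\pi^2\Theta$. By the inequality of arithmetic and geometric means,
\begin{align*}
8\int_\Sigma\Big(|\nabla\vp|^2+\frac{H^2\vp^2}{12}\Big)&\geq8\pi^2\Theta+8\pi^2\Theta+\frac12\int_\Sigma\vp^6\\
&\geq6(2\pi^2\Theta)^{2/3}\Big(\int_\Sigma\vp^6\Big)^{1/3}.\qedhere
\end{align*}
\end{proof}

\section{Minimal graphs in conformal cones}
Here $M$ is a complete manifold of dimension $n\geq2$, and $D$ and $B_r=B_r(o)$ refer to $M$.

\begin{theorem}\label{thm:grad}
Suppose $\Ric\geq-\Lambda R^{-2}$ on $B_R$. Let $u\in C^2(B_R)$ solve \eqref{eq:graph}, where $\beta\in C^1$ satisfies $\beta^2\leq\Lambda R^{-2}$ and $\beta'\geq-\Lambda R^{-2}$ on the range of $u$. Then, with $C=C(n,\Lambda)$,
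\[
|Du(o)|\leq\exp\Big(C+C\,\frac{\sup_{B_R}u-u(o)}R\Big).
\]
The same holds with $u(o)-\inf_{B_R}u$ in the numerator.
\end{theorem}

\begin{Rem}
Once Theorem \ref{thm:sob} is available, we can follow Trudinger's Euclidean argument \cite[section 16.2]{GT}. The volume of $B_R$ cancels, which is why no noncollapsing is needed.
\end{Rem}

\begin{proof}
The second assertion follows from the first applied to $-u$. After scaling and a vertical translation, $R=20$ and $u(o)=0$. Put $L=1+\sup_{B_R}u$ and $V=\vol B_1$. Let $\Sigma$ be the graph of $u$ in the product $N=M\times\R$, and put $w=1/W$. For the upward normal, $H=-\beta(u)w$, so $|H|\leq C$.

By elliptic regularity $u\in W^{3,s}_{loc}$ for all $s<\infty$. Since $\partial_r$ is parallel, we have almost everywhere
\begin{equation}\label{eq:jacobi}
\Delta_\Sigma w+(|A|^2+\Ric(\nu,\nu))w=\la\nabla H,\nabla u\ra .
\end{equation}
As $|\nabla u|\leq1$, the function $\ell=\log W\geq0$ satisfies
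\begin{equation}\label{eq:ell}
\begin{split}
\Delta_\Sigma\ell&=|\nabla\ell|^2-\beta\la\nabla\ell,\nabla u\ra+\beta'|\nabla u|^2+|A|^2+\Ric(\nu,\nu)\\
&\geq\tfrac12|\nabla\ell|^2-C.
\end{split}
\end{equation}
The unit ball of $N$ about $(o,0)$ has volume comparable to $V$. By \eqref{eq:moser} we can apply Lemma \ref{lem:mean} to $1+\ell$, with the area measure divided by $V$. This gives
\begin{equation}\label{eq:mv}
\ell(o)\leq\frac CV\int_{B_1\cap\{|u|<1\}}(1+\ell)W .
\end{equation}

It remains to bound the integral by $CLV$. For $j=1,2,3$ put $\Omega_j=B_j\cap\{u>-j\}$. Let $0\leq\eta_j\leq1$ equal $1$ on $B_j$ and $0$ outside $B_{j+1}$, with $|D\eta_j|\leq1$. Test \eqref{eq:graph} with $\eta_3(u+3)_+$ and use $W\leq1+|Du|^2/W$. This gives
\[
\int_{\Omega_3}W\leq CLV.
\]
Next test \eqref{eq:ell} on $\Sigma$ with the square of $\eta_2\min((u+3)_+,1)$. This gives
\[
\int_{\Omega_2}|\nabla\ell|^2W\leq C\int_{\Omega_3}W\leq CLV.
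\]
Finally test \eqref{eq:graph} with $\eta_1\ell\min((u+1)_+,2)$. Since $\ell\leq W$ and $|D\ell|\leq W|\nabla\ell|$,
\[
\int_{B_1\cap\{|u|<1\}}\ell\,\frac{|Du|^2}W\leq C\int_{\Omega_2}(\ell+|D\ell|)\leq C\int_{\Omega_2}(1+|\nabla\ell|)W\leq CLV.
\]
Because $\ell W\leq1+\ell|Du|^2/W$, \eqref{eq:mv} yields $\ell(o)\leq CL$.
\end{proof}

Letting $R\to\infty$ about each point gives the following result. It was known under extra curvature or volume assumptions \cite{DJX,CGMR,D2}, and for small $a$ \cite{D3}.

\begin{cor}
Let $M$ be complete with $\Ric\geq0$. If an entire solution of the minimal surface equation satisfies $u\leq a\dist(o,\cdot)+b$ for constants $a,b\geq0$, then $|Du|\leq e^{C(n)(1+a)}$ on $M$.
\end{cor}

\section{The case of area minimizing boundaries}
Let $E\subset N$ be a set that minimizes perimeter in an open set, with respect to compactly supported changes. The support $\Sigma$ of its perimeter measure is called an \emph{area minimizing boundary}. It is a smooth embedded minimal hypersurface $\reg\Sigma$ outside a closed set $\sing\Sigma$ of dimension at most $n-7$ \cite{Giu,Si}.

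\begin{theorem}\label{thm:poinc}
Suppose $\Ric\geq-\Lambda R^{-2}$ on $B_R(o)\subset N$. Let $\Sigma$ be an area minimizing boundary in $B_R(o)$ with $o\in\Sigma$. There are constants $\lambda\in(0,1)$ and $C$, depending only on $n$ and $\Lambda$, such that every Lipschitz function $f$ satisfies
\[
\inf_{c\in\R}\int_{\Sigma\cap B_{\lambda R}(o)}(f-c)^2\leq CR^2\int_{\Sigma\cap B_R(o)}|\nabla f|^2 .
\]
\end{theorem}

Write $B_r=B_r(o)$. After scaling we may assume that $E$ minimizes in $B_{200}$ and that $\Ric\geq-\kappa$ there, where $\kappa=\kappa(n)\in(0,1]$ is fixed in Step 4 below. We divide both the volume and the area measure by $\vol B_1$, so that $\vol B_1=1$. In the rest of this section $C$ depends only on $n$, and not on $\kappa$.

\subsection{Consequences of minimality}
Let $E^+$ and $E^-$ be the open subsets of $B_{200}\setminus\Sigma$ which represent $E$ and its complement, and let $d=\dist(\cdot,\Sigma)$.

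\begin{lem}
Let $x\in\Sigma\cap B_{10}$, let $0<r\leq1$, and let $v$ be Lipschitz on $N$. Then
\begin{gather}
C^{-1}\vol B_r(x)\leq r\,|\Sigma\cap B_r(x)|\leq C\vol B_r(x),\label{eq:dens}\\
\int_{\Sigma\cap B_r(x)}|v-v_{B_{4r}(x)}|\leq C\int_{B_{4r}(x)}|Dv|,\label{eq:trp}
\end{gather}
and $\Delta d\leq d$ weakly in $B_{10}\setminus\Sigma$. If $v$ has compact support in $B_{10}$, then for either sign
\begin{gather}
\int_\Sigma|v|\leq\int_{E^\pm}|Dv|,\label{eq:trace}\\
\|v\|_{L^{2^*}(E^\pm)}\leq C\|Dv\|_{L^2(E^\pm)},\label{eq:sobE}\\
\int_{E^\pm\cap\{d<r\}}|v|\leq Cr\int_{E^\pm}|Dv|.\label{eq:tube}
\end{gather}
\end{lem}

\begin{proof}
Compare $E^\pm$ with $E^\pm\setminus\{|v|>s\}$. For almost every $s>0$ this gives $|\Sigma\cap\{|v|>s\}|\leq|E^\pm\cap\{|v|=s\}|$. The coarea formula gives \eqref{eq:trace}, in fact for supports in $B_{200}$. With a cutoff function and \eqref{eq:buser} we obtain \eqref{eq:trp} and the upper bound in \eqref{eq:dens}.

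By \eqref{eq:trace}, the total variation of $v1_{E^\pm}$ is at most $2\int_{E^\pm}|Dv|$. Also $N\neq B_{200}$, since otherwise the empty set would be a competitor for $E$. So \eqref{eq:amb} holds on $E^\pm$ without the term $|v|$, and \eqref{eq:sobE} follows. It also follows that $m(s)=\vol(E^\pm\cap B_s(x))>0$ satisfies
\[
m^{\frac n{n+1}}\leq Cr(\vol B_r(x))^{-\frac1{n+1}}m'\qquad\text{for almost every }s<r.
\]
Hence $m(r)\geq C^{-1}\vol B_r(x)$ for both signs, and \eqref{eq:buser} gives the lower bound in \eqref{eq:dens}.

A nearest point of $\Sigma$ to a point of $B_{10}\setminus\Sigma$ is regular, because its tangent cones lie in a half-space. Along minimizing normal segments write the volume element as $J(y,\rho)\,d\rho\,dy$, with $y\in\reg\Sigma$ and $J(y,0)=1$. Since $H=0$, the Riccati equation gives $\partial_\rho\log J\leq\rho$. This yields $\Delta d\leq d$. For $\rho\leq1$ it also yields
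\[
(|v|J)(y,\rho)\leq2|v(y)|+2\int_0^\rho(|Dv|J)(y,s)\,ds .
\]
Integrating over $\rho<r$ and over $y$, and using \eqref{eq:trace}, we get \eqref{eq:tube}.
\end{proof}

Since $\mathcal H^{n-2}(\sing\Sigma)=0$, \eqref{eq:dens} and the usual covering argument give smooth functions $0\leq\xi_j\leq1$ on $N$ with the following properties. They vanish near $\sing\Sigma\cap\bar B_{10}$, they tend to $1$ almost everywhere on $\Sigma$ and on $N$, and
\begin{equation}\label{eq:cut}
\int_\Sigma|D\xi_j|^2+\int_N|D\xi_j|^2\to0.
\end{equation}

\subsection{Quantitative connectedness}
The heart of the proof is that $\Sigma$ cannot almost fall into two pieces which both come close to $o$.

\begin{pro}\label{pro:conn}
For every $\delta>0$ there are $\theta\in(0,\frac18)$ and $\eps>0$, depending only on $n$ and $\delta$, with the following property. If a Borel set $U\subset\Sigma$ and a Lipschitz function $f:\Sigma\to[0,1]$ satisfy
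\[
\int_{\Sigma\cap B_9}|\nabla f|^2+|f-1_U|\leq\eps,
\]
then $\min\big(|U\cap B_\theta|,\,|\Sigma\cap B_\theta\setminus U|\big)\leq\delta\,|\Sigma\cap B_\theta|$.
\end{pro}

In Steps 1 and 2 we show that $U$ and its complement meet along a set of codimension greater than two in $\Sigma$. Codimension two is also the threshold in Ilmanen's maximum principle \cite{Il}. In Steps 3 to 5 we take a harmonic function with boundary values close to $1_U$. Its gradient is a Neumann subsolution away from that set, and the set is too small to matter.

\begin{proof}
Put $p=2n/(n-1)>2$. Let $t\in(0,\frac1{10})$, to be chosen after $\theta$, and put $\eps=t^p$.

\emph{Step 1: an extension of $f$.} By \eqref{eq:cut} there is $\xi\in C_c^\infty(\reg\Sigma\cap B_9)$ with $0\leq\xi\leq1$ and
\[
\int_{\Sigma\cap B_8}|\nabla\xi|^2+(1-\xi^2)\leq\eps .
\]
We may assume that $f$ is smooth near $\spt\xi$, at the cost of replacing $\eps$ by $2\eps$ in the hypothesis. Let $h\in W_0^{1,2}(B_{10})$ minimize
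\[
\int_{B_{10}}|Dh|^2+\frac1\eps\int_\Sigma\xi^2(h-f)^2 .
\]
Then $0\leq h\leq1$, and $h$ solves \eqref{eq:pot} with $\mu=0$ and $\sigma=\eps^{-1}\xi^2(f-h)$. In particular $h$ is smooth near $\sing\Sigma$. On each of $E^\pm$ the function $g=|Dh|$ is the restriction of a locally Lipschitz function. Denote its boundary values by $g_\pm$.

Let $0\leq\zeta\leq1$ equal $1$ on $B_7$ and $0$ outside $B_8$, with $|D\zeta|\leq1$. Put
\[
X=\int_{N\setminus\Sigma}\zeta^4|D^2h|^2,\qquad Y=\int_N\zeta^2g^2 .
\]
Bochner's formula and Lemma \ref{lem:reilly} with $q=0$ give
\begin{equation}\label{eq:XY}
2X-2Y-8\sqrt{XY}\leq\int_\Sigma4\zeta^4\la\nabla\sigma,\nabla h\ra+8\zeta^3|\sigma||\nabla h| .
\end{equation}
The first term on the right contributes at most $C$, because
\begin{align*}
\eps\la\nabla\sigma,\nabla h\ra&=\xi^2\la\nabla f,\nabla h\ra-\xi^2|\nabla h|^2+2\xi(f-h)\la\nabla\xi,\nabla h\ra\\
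&\leq\tfrac12\xi^2|\nabla f|^2+2|\nabla\xi|^2 .
\end{align*}
For the second term note that $|\sigma|\leq g_++g_-$ and $|\nabla h|\leq\min(g_+,g_-)$. So by \eqref{eq:trace},
\[
\int_\Sigma\zeta^3|\sigma||\nabla h|\leq\int_\Sigma\zeta^3(g_+^2+g_-^2)\leq3Y+2\sqrt{XY}.
\]
Thus \eqref{eq:XY} gives $X\leq C+CY$. Again by \eqref{eq:trace}, $\int_\Sigma\zeta^2|\sigma|\leq C(\sqrt X+\sqrt Y)$. Testing \eqref{eq:pot} with $\zeta^2h$ now gives $Y\leq C(\sqrt X+\sqrt Y)$. Together these inequalities show that
\[
X+Y+\int_\Sigma\zeta^2|\sigma|\leq C.
\]

The bound on $\sigma$ gives
\begin{equation}\label{eq:hU}
\int_{\Sigma\cap B_7}|h-1_U|\leq C\eps .
\end{equation}
The bounds on $X$ and $Y$, with \eqref{eq:sobE}, give $\|\zeta^2g\|_{L^{2^*}}\leq C$. As $2(p-1)=2^*$, we get $\int_{E^\pm}|D(\zeta^2g)^p|\leq C$. Applying \eqref{eq:tube} to $\zeta$ and to $(\zeta^2g)^p$, we conclude that
\begin{equation}\label{eq:gp}
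\int_{B_7\cap\{d<4t\}}(1+g^p)\leq Ct .
\end{equation}

\emph{Step 2: the transition set is small.} On $B_6$ define
\[
\tilde h(x)=\frac{\int_N(2t-\dist(x,y))_+\,h(y)\,dy}{\int_N(2t-\dist(x,y))_+\,dy}.
\]
For every constant $c$ and almost every $x$, volume doubling gives
\[
|\tilde h(x)-c|+t|D\tilde h(x)|\leq C\,(|h-c|)_{B_{2t}(x)} .
\]
Hence $|D\tilde h|\leq C/t$. By \eqref{eq:buser} we also have $|D\tilde h(x)|\leq Cg_{B_{2t}(x)}$, and so $\int_{B_5}|D\tilde h|^2\leq C$. For $x\in\Sigma\cap B_5$ take $c=h_{B_{4t}(x)}$ and use \eqref{eq:buser}, \eqref{eq:dens} and \eqref{eq:trp}. This gives
\begin{equation}\label{eq:moll}
\int_{\Sigma\cap B_t(x)}|h-\tilde h(x)|+|h-\tilde h|\leq C\int_{B_{4t}(x)}g .
\end{equation}

Put $F=\min((3\tilde h-1)_+,1)$, so that $|F-1_U|\leq3|\tilde h-1_U|$ on $\Sigma$. Sum \eqref{eq:moll} over a maximal $t$-separated subset of $\Sigma\cap B_4$. The balls $B_{4t}(x)$ have bounded overlap, so \eqref{eq:hU} and \eqref{eq:gp} give
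\begin{equation}\label{eq:FU}
\int_{\Sigma\cap B_4}|F-1_U|\leq Ct .
\end{equation}

Define
\[
\Sigma_*=\{x\in\Sigma\cap\bar B_4:\tfrac14\leq\tilde h(x)\leq\tfrac34\},\qquad Z_j=\{\dist(\cdot,\Sigma_*)<jt\}.
\]
If $x\in\Sigma_*$, then $|1_U-\tilde h(x)|\geq\frac14$ everywhere on $\Sigma$. By \eqref{eq:moll},
\[
\tfrac14|\Sigma\cap B_t(x)|\leq\int_{\Sigma\cap B_t(x)}|h-1_U|+C\int_{B_{4t}(x)}g .
\]
Use $g\leq a/t+(t/a)^{p-1}g^p$. If $a=a(n)$ is small, \eqref{eq:dens} lets us absorb the contribution of $a/t$ into the left side. Summing over a maximal $t$-separated set $\{x_i\}\subset\Sigma_*$, we find $\sum_i|\Sigma\cap B_t(x_i)|\leq Ct^p$. By \eqref{eq:dens},
\begin{equation}\label{eq:Z}
\vol Z_3\leq Ct^{p+1}.
\end{equation}

\emph{Step 3: a second harmonic function.} Let $k\in F+W^{1,2}_0(B_5\setminus\Sigma)$ be harmonic in $B_5\setminus\Sigma$, and put $\gamma=|Dk|$. Then $0\leq k\leq1$ and
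\begin{equation}\label{eq:energy}
\int_{B_5}\gamma^2\leq\int_{B_5}|DF|^2\leq C.
\end{equation}
We claim that, with $C_1=C_1(n)$,
\begin{equation}\label{eq:crude}
\gamma\leq C_1/t\qquad\text{on }B_3\setminus(\Sigma\cup Z_1).
\end{equation}
Since $|D\tilde h|\leq C/t$, there is $s=c(n)t\leq t$ such that $F\equiv0$ or $F\equiv1$ on $B_s(x)$ whenever $x\in\Sigma\cap B_4\setminus\Sigma_*$. Let $y\in B_3\setminus(\Sigma\cup Z_1)$. If $d(y)\geq s$, the Cheng--Yau estimate gives \eqref{eq:crude} at $y$.

Otherwise let $x\in\Sigma$ be a nearest point to $y$. Then $x\notin\Sigma_*$. Replacing $k$ by $1-k$ if necessary, assume $F\equiv0$ on $B_s(x)$. Consider
\[
b=a\,\frac ds\Big(2-\frac ds\Big)+\frac{\dist(x,\cdot)^2}{s^2}.
\]
Because $\Delta d\leq d$, we have $\Delta b\leq2a-(2a-C)s^{-2}\leq0$ weakly on $B_s(x)\setminus\Sigma$ if $a=a(n)$ is large. Also $b\geq0$, and $b\geq1$ on $\partial B_s(x)$. The weak maximum principle gives $k\leq b$, so $k(y)\leq Cd(y)/s$. The Cheng--Yau estimate on $B_{d(y)}(y)$ now proves \eqref{eq:crude}.

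\emph{Step 4: removing the transition set.} We work in $E^+$; the argument in $E^-$ is the same. Let $\mathcal W$ be the closure, in the norm $\|Dv\|_{L^2(E^+)}$, of the Lipschitz functions with compact support in $B_5$.

Near each point of $\reg\Sigma\cap B_3\setminus\bar Z_1$ the function $k$ is smooth up to $\Sigma$ and constant on $\Sigma$. As $H=0$, \eqref{eq:normal} shows that $\partial_\nu\gamma^2=0$ there. Apply the inequalities of Bochner and Kato to $\sqrt{\gamma^2+a}$ and let $a\to0$. We obtain
\begin{equation}\label{eq:sub}
\int_{E^+}\la D\gamma,D\psi\ra-\kappa\gamma\psi\leq0
\end{equation}
for all Lipschitz $\psi\geq0$ with compact support in $B_3\setminus(\bar Z_1\cup\sing\Sigma)$. Note that $\psi$ need not vanish on $\Sigma$.

Now let $\psi\geq0$ have compact support in $B_3\setminus\bar Z_1$. Test \eqref{eq:sub} with $\psi^2\xi_j^2\gamma$ and use \eqref{eq:cut} and \eqref{eq:crude}. This shows that $\psi\gamma\in\mathcal W$. Testing with $\psi\xi_j$ then shows that \eqref{eq:sub} holds for this $\psi$ as well.

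We need an elementary consequence of \eqref{eq:sobE}. For $0\leq v\in\mathcal W$,
\begin{equation}\label{eq:L1}
\int_{E^+}|D\min(v,r)|^2\leq ar\ \text{ for all }r>0\quad\Longrightarrow\quad\int_{E^+}v\leq Ca .
\end{equation}
Indeed, $\vol\{v>r\}\leq C\min\big(1,(a/r)^{2^*/2}\big)$.

Let $v_1\in\mathcal W$ minimize the Dirichlet integral subject to $v_1\geq1$ on $E^+\cap Z_2$. Then $0\leq v_1\leq1$, and $\int_{E^+}\la Dv_1,D\psi\ra\geq0$ for $0\leq\psi\in\mathcal W$. By \eqref{eq:Z}, $\int_{E^+}|Dv_1|^2\leq Ct^{p-1}$. For $0<r\leq1$ the function $\min(v_1,r)-rv_1$ vanishes on $E^+\cap Z_2$, so it is an admissible variation of either sign. This gives
\[
\int_{E^+}|D\min(v_1,r)|^2=r\int_{E^+}|Dv_1|^2 .
\]
By \eqref{eq:L1}, $\int_{E^+}v_1\leq Ct^{p-1}$.

If $\kappa$ is small, \eqref{eq:sobE} and the Lax--Milgram theorem give $0\leq v_2\in\mathcal W$ with
\[
\int_{E^+}\la Dv_2,D\psi\ra=\kappa\int_{E^+}(v_1+v_2)\psi\qquad\text{for all }\psi\in\mathcal W.
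\]
Testing with $\min(v_2,r)$ and using \eqref{eq:L1}, we get $\int v_2\leq C\kappa\int(v_1+v_2)$. We fix $\kappa=\kappa(n)$ so small that also $C\kappa\leq\frac12$. Then $v=v_1+v_2$ satisfies the reverse of \eqref{eq:sub} in $B_5$. Moreover $v\geq1$ on $E^+\cap Z_2$, and $\int_{E^+}v\leq Ct^{p-1}$.

On $E^+\cap B_3$ define $\omega=(\gamma-C_1v/t)_+$ outside $Z_1$ and $\omega=0$ on $Z_1$. By \eqref{eq:crude}, $\omega$ is bounded and vanishes on $Z_2$. Outside $\bar Z_1$ it is the positive part of a subsolution. Hence $\omega$ satisfies \eqref{eq:sub} for all $\psi\geq0$ with compact support in $B_3$. By \eqref{eq:sobE}, \eqref{eq:energy} and Lemma \ref{lem:mean}, $\omega\leq C$ on $E^+\cap B_{1/2}$. Also $\int_{Z_1}\gamma\leq C(\vol Z_1)^{1/2}\leq Ct$. Adding the estimates for $E^+$ and $E^-$, we obtain for every $\theta<\frac18$
\begin{equation}\label{eq:final}
\int_{B_{4\theta}}\gamma\leq C\vol B_\theta+Ct^{p-2}+Ct .
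\end{equation}

\emph{Step 5: conclusion.} Recall that $p>2$ and $\vol B_\theta\geq C^{-1}\theta^{n+1}$. So we can choose $t=t(n,\theta)$ with $t^{p-2}+t\leq\vol B_\theta$. The function $k$ is a $W^{1,2}$ limit of Lipschitz functions equal to $F$ on $\Sigma$. Hence \eqref{eq:trp}, \eqref{eq:FU}, \eqref{eq:final} and \eqref{eq:dens} give a constant $c$ with
\[
\int_{\Sigma\cap B_\theta}|1_U-c|\leq C\vol B_\theta\leq C\theta\,|\Sigma\cap B_\theta| .
\]
One of $|c|$ and $|1-c|$ is at least $\frac12$. The proposition follows if $2C\theta\leq\delta$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:poinc}}
\begin{proof}
Let $\delta=\delta(n)$ be small, to be fixed below. Take $\theta$ and $\eps$ from Proposition \ref{pro:conn}. Put $\rho=\theta/2$, and let $m$ be the area measure divided by $|\Sigma\cap B_\rho|$. By \eqref{eq:dens}, $m(B_\theta)\leq C_2$ with $C_2$ independent of $\delta$. We claim that if $0\leq f\leq1$ is Lipschitz and $m(\{f=0\}\cap B_\rho)\geq\frac12$, then
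\begin{equation}\label{eq:weak}
m(\{f=1\}\cap B_\rho)\leq Ce,\qquad e=\int_{\Sigma\cap B_9}|\nabla f|^2 .
\end{equation}

For $j\geq0$ put
\[
r_j=(1+2^{-j})\rho,\qquad s_j=1-2^{-j-1},\qquad m_j=m(\{f>s_j\}\cap B_{r_j}).
\]
Apply \eqref{eq:fk}, with $R=\theta$, to $(f-s_j)_+$ times a cutoff function between $B_{r_{j+1}}$ and $B_{r_j}$. The singular set is harmless by \eqref{eq:cut}. We get
\[
m_{j+1}\leq C_34^jm_j^{2/n}(e'+m_j),\qquad e'=\rho^2\int_{B_\theta}|\nabla f|^2\,dm,
\]
where $C_3$ is also independent of $\delta$. There is $\delta_0=\delta_0(n)\in(0,\frac12)$ such that $m_0\leq\delta_0$ and $m_{j+1}\leq2C_34^jm_j^{1+2/n}$ together force $m_j\to0$. Fix $\delta=\delta_0/C_2$. If $m_0\leq\delta_0$, then either $m_j\leq e'$ for some $j$, or $m_j\to0$. In both cases \eqref{eq:weak} holds.

Since \eqref{eq:weak} is trivial when $e$ is bounded below, it remains to show that $m_0\leq\delta_0$ when $e$ is small. Given an integer $J$, there is $i\in\{0,\dots,J-1\}$ with
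\[
|\Sigma\cap B_9\cap\{i<2Jf<i+1\}|\leq C/J.
\]
Put $\tilde f=\min((2Jf-i)_+,1)$ and $U=\{\tilde f=1\}$. Then
\[
\int_{\Sigma\cap B_9}|\nabla\tilde f|^2+|\tilde f-1_U|\leq4J^2e+C/J\leq\eps
\]
if $J=J(n)$ is large and $e\leq e_0(n)$. The set $U$ contains $\{f\geq\frac12\}$ and is disjoint from $\{f=0\}$. So Proposition \ref{pro:conn} gives $m_0\leq\delta_0$, and \eqref{eq:weak} is proved.

Now let $f$ be any Lipschitz function, and let $c$ be a median of $f$ on $\Sigma\cap B_\rho$. Apply \eqref{eq:weak} to $\min((\pm2^{-i}(f-c)-1)_+,1)$ for $i\in\mathbb Z$. Multiply by $4^i$ and sum. The gradients of these functions are carried by disjoint sets, so
\[
\int_{\Sigma\cap B_\rho}(f-c)^2\leq C\int_{\Sigma\cap B_9}|\nabla f|^2 .
\]
Scaling back gives the theorem.
\end{proof}

\subsection{Applications}
In Euclidean space the following statements are due to Bombieri and Giusti \cite{BG}. For minimal graphs over manifolds of Euclidean volume growth see \cite{D2}.

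\begin{cor}\label{cor:appl}
Let $N^{n+1}$ and $M^n$ be complete and connected with $\Ric\geq0$. Below $C=C(n)$.
\begin{enumerate}
\item Let $\Sigma$ be an area minimizing boundary in $N$. Every nonnegative superharmonic function $v\in C^2(\reg\Sigma)$ satisfies, for all $x\in\Sigma$ and $r>0$,
\[
\frac1{|\Sigma\cap B_r(x)|}\int_{\Sigma\cap B_r(x)}v\leq C\inf_{\reg\Sigma\cap B_r(x)}v .
\]
If $v$ is harmonic and bounded on bounded sets, it is constant. In particular $\reg\Sigma$ is connected.
\item A nonempty area minimizing boundary in $M\times\R$ which lies in $M\times[0,\infty)$ is a slice $M\times\{c\}$.
\item Every entire solution of the minimal surface equation on $M$ satisfies
\[
\sup_{B_R(o)}|Du|\leq C\Big(1+\frac{\sup_{B_R(o)}|u-u(o)|}R\Big)^n .
\]
\end{enumerate}
\end{cor}

\begin{proof}
(1) By \eqref{eq:dens} the area measure is doubling at all scales. Theorems \ref{thm:sob} and \ref{thm:poinc} hold at all scales with $\Lambda=0$. For $a>0$ the function $\min(v,1/a)+a$ is a bounded weak supersolution across $\sing\Sigma$, by \eqref{eq:cut} and Caccioppoli's inequality. Apply Lemma \ref{lem:harnack} and let $a\to0$. If $v$ is harmonic and bounded on bounded sets, the means of $v-\inf v$ over $\Sigma\cap B_r(x)$ therefore tend to zero as $r\to\infty$. By Lemma \ref{lem:mean}, $v$ is constant.

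(2) The height function is harmonic on $\reg\Sigma$, so $\Sigma\subset M\times\{c\}$ by (1). Then $1_E$ is constant on each of the two components of the complement of this slice. As $\Sigma\neq\emptyset$, it is the whole slice.

(3) The graph $\Sigma$ is calibrated, so it is an area minimizing boundary. By \eqref{eq:jacobi}, $w=1/W$ is superharmonic. Let $\mathbf B$ be the ball of $M\times\R$ about $(o,u(o))$ of radius $r=R+\sup_{B_R(o)}|u-u(o)|$. It contains the graph over $B_R(o)$, so $\int_{\Sigma\cap\mathbf B}w\geq\vol B_R(o)$. By \eqref{eq:dens} and the Bishop--Gromov theorem,
\[
|\Sigma\cap\mathbf B|\leq C\vol B_r(o)\leq C(r/R)^n\vol B_R(o).
\]
Now (1) gives $w\geq C^{-1}(R/r)^n$ over $B_R(o)$.
\end{proof}

\section{Codimension one and area minimality are necessary}
Theorem \ref{thm:sob} fails in codimension two. For $k\geq2$, Calabi \cite{Ca} constructed a complete Ricci flat K\"ahler metric of Euclidean volume growth on the canonical bundle of $\mathbb{CP}^{k-1}$. The zero section $\Sigma$ is a compact minimal submanifold of dimension $n=2k-2$. The analogue of \eqref{eq:moser}, with $V=R^{-2}\vol B_R(o)$ and $\vp=1$, would give $V\leq C|\Sigma|$ for all large $R$. But $V\to\infty$.

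Theorem \ref{thm:poinc} fails for stable minimal hypersurfaces that do not minimize area, as two nearby parallel hyperplanes in $\R^{n+1}$ show.

\appendix
\section{Some iteration arguments}
The three lemmas below are standard. The first is the truncation argument of \cite{BCLS}.

\begin{lem}\label{lem:trunc}
If \eqref{eq:fk} holds for all Lipschitz $\vp$ with compact support, then so do \eqref{eq:moser} and \eqref{eq:sob}.
\end{lem}

\begin{proof}
Assume $\vp\geq0$. For $j\in\mathbb Z$ put $\vp_j=\min((\vp-2^j)_+,2^j)$ and $a_j=|\{\vp>2^j\}|$. Then $\sum_jQ(\vp_j)\leq Q(\vp)$, and \eqref{eq:fk} gives
\[
4^ja_{j+1}\leq C(a_j/V)^{2/n}Q(\vp_j).
\]
Multiply by $2^{2js/n}$, use $2^{js}a_j\leq\int_\Sigma\vp^s$, and sum. The result is
\[
\int_\Sigma\vp^{2+2s/n}\leq CV^{-2/n}Q(\vp)\Big(\int_\Sigma\vp^s\Big)^{2/n}.
\]
Take $s=2$ and $s=2n/(n-2)$.
\end{proof}

The other two are the outcome of Moser's iteration \cite{Mo}; see \cite{BG} and \cite[Chapter 2]{SC}. The underlying space is $\Sigma$ or $E^\pm$, with a constant multiple $m$ of its Riemannian measure. Balls are those of $N$, and cutoff functions are functions of the distance in $N$.

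\begin{lem}\label{lem:mean}
Suppose that, for some $\chi>1$ and $K>0$ and for all $\vp$ supported in $B_1$,
\[
\|\vp\|^2_{L^{2\chi}(m)}\leq K\int(|\nabla\vp|^2+\vp^2)\,dm.
\]
Let $v\geq0$ be locally bounded and of locally finite energy. Suppose that $\int\la\nabla v,\nabla\psi\ra\,dm\leq K\int v\psi\,dm$ for all $\psi\geq0$ supported in $B_1$. Then
\[
\sup_{B_{1/2}}v\leq C(\chi,K)\int_{B_1}v\,dm.
\]
\end{lem}

\begin{lem}\label{lem:harnack}
Suppose that the area measure of $\Sigma$ is doubling. Suppose also that \eqref{eq:moser}, with $H=0$ and $V=|\Sigma\cap B_R|$, and the inequality of Theorem \ref{thm:poinc} hold on all balls centered on $\Sigma$, with uniform constants. Then the mean of a positive weak supersolution of $\Delta_\Sigma v=0$ over any such ball is at most $C$ times its infimum there, where $C$ depends only on $n$ and these constants.
\end{lem}

\begin{thebibliography}{99}
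\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri. Sharp geometric inequalities for closed hypersurfaces in manifolds with nonnegative Ricci curvature. \emph{Invent. Math.} 222, 2020.
\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste. Sobolev inequalities in disguise. \emph{Indiana Univ. Math. J.} 44, 1995.
\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda. Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche. \emph{Arch. Rational Mech. Anal.} 32, 1969.
\bibitem{BG} E. Bombieri and E. Giusti. Harnack's inequality for elliptic differential equations on minimal surfaces. \emph{Invent. Math.} 15, 1972.
\bibitem{Br} S. Brendle. Sobolev inequalities in manifolds with nonnegative curvature. \emph{Comm. Pure Appl. Math.} 76, 2023.
\bibitem{Bu} P. Buser. A note on the isoperimetric constant. \emph{Ann. Sci. \'Ecole Norm. Sup.} 15, 1982.
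\bibitem{Ca} E. Calabi. M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes. \emph{Ann. Sci. \'Ecole Norm. Sup.} 12, 1979.
\bibitem{CY} S. Y. Cheng and S. T. Yau. Differential equations on Riemannian manifolds and their geometric applications. \emph{Comm. Pure Appl. Math.} 28, 1975.
\bibitem{CW} H. I. Choi and A. N. Wang. A first eigenvalue estimate for minimal hypersurfaces. \emph{J. Differential Geom.} 18, 1983.
\bibitem{Co} T. H. Colding. New monotonicity formulas for Ricci curvature and applications. I. \emph{Acta Math.} 209, 2012.
\bibitem{CGMR} G. Colombo, E. S. Gama, L. Mari and M. Rigoli. Nonnegative Ricci curvature and minimal graphs with linear growth. \emph{Anal. PDE} 17, 2024.
\bibitem{CMMR} G. Colombo, M. Magliaro, L. Mari and M. Rigoli. Bernstein and half-space properties for minimal graphs under Ricci lower bounds. \emph{Int. Math. Res. Not.}, 2022.
\bibitem{D1} Q. Ding. Liouville-type theorems for minimal graphs over manifolds. \emph{Anal. PDE} 14, 2021.
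\bibitem{D2} Q. Ding. Poincar\'e inequality on minimal graphs over manifolds and applications. arXiv:2111.04458.
\bibitem{D3} Q. Ding. Liouville theorem for minimal graphs over manifolds of nonnegative Ricci curvature. arXiv:2401.03394.
\bibitem{DJX} Q. Ding, J. Jost and Y. L. Xin. Minimal graphic functions on manifolds of nonnegative Ricci curvature. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem{GZ} Q. Gao and H. Zhou. The area minimizing problem in conformal cones. arXiv:2001.06207.
\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.
\bibitem{Giu} E. Giusti. \emph{Minimal surfaces and functions of bounded variation}. Birkh\"auser, 1984.
\bibitem{GG} M. Golubitsky and V. Guillemin. \emph{Stable mappings and their singularities}. Springer, 1973.
\bibitem{HS} D. Hoffman and J. Spruck. Sobolev and isoperimetric inequalities for Riemannian submanifolds. \emph{Comm. Pure Appl. Math.} 27, 1974.
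\bibitem{Il} T. Ilmanen. A strong maximum principle for singular minimal hypersurfaces. \emph{Calc. Var. Partial Differential Equations} 4, 1996.
\bibitem{MW} H. Ma and J. Wu. Sobolev inequalities in manifolds with nonnegative intermediate Ricci curvature. \emph{J. Geom. Anal.} 34, 2024.
\bibitem{MS} J. H. Michael and L. M. Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.} 26, 1973.
\bibitem{Mo} J. Moser. On Harnack's theorem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} 14, 1961.
\bibitem{Re} R. C. Reilly. Applications of the Hessian operator in a Riemannian manifold. \emph{Indiana Univ. Math. J.} 26, 1977.
\bibitem{RSS} H. Rosenberg, F. Schulze and J. Spruck. The half-space property and entire positive minimal graphs in $M\times\R$. \emph{J. Differential Geom.} 95, 2013.
\bibitem{SC} L. Saloff-Coste. \emph{Aspects of Sobolev-type inequalities}. Cambridge University Press, 2002.
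\bibitem{Si} L. Simon. \emph{Lectures on geometric measure theory}. Australian National University, 1983.
\bibitem{Wh} B. White. Which ambient spaces admit isoperimetric inequalities for submanifolds? \emph{J. Differential Geom.} 83, 2009.
\end{thebibliography}
\end{document}
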